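\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\af}{\mathfrak a}\newcommand{\hf}{\mathfrak h}
\newcommand{\N}{\mathsf N}\newcommand{\M}{\mathcal M}\newcommand{\Ha}{\mathcal H}
\newcommand{\U}{\mathcal U}\newcommand{\one}{\mathbf 1}\newcommand{\ep}{\epsilon}
\newcommand{\bs}{\backslash}\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\res}{res}
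\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\erf}{erf}

\title[Torsion of locally symmetric spaces]{Reidemeister torsion and analytic torsion of locally symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Cheeger--M\"uller theorem for non compact arithmetic locally symmetric manifolds of any rational rank, in the presence of continuous spectrum. It holds for all irreducible coefficient systems whose highest weight avoids finitely many hyperplanes, provided the group has no rational factor $SL_2$. The Reidemeister torsion of the Borel--Serre compactification, in the Eisenstein basis, equals the regularised analytic torsion of Matz and M\"uller times one explicit anomaly factor for each boundary face. This factor is an analytic torsion of the face, weighted by the Gaussian measure of a Weyl chamber. For $SL_3(\Z)$ the anomaly reduces to Euler characteristics and a count of cusps.
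\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How does the Cheeger--M\"uller theorem read on a non compact arithmetic quotient $X=\Gamma\bs S$ of a symmetric space, when the rational rank is larger than one? On a closed manifold the theorem identifies the analytic torsion with the Reidemeister torsion \cite{Che,Mul1,Mul2,BZ}. Through it Bergeron and Venkatesh \cite{BV} reached the torsion in the cohomology of cocompact arithmetic groups. Groups like $SL_n(\Z)$ are not cocompact, and they are a main reason for seeking versions of the theorem on singular spaces.

On singular spaces the combinatorial side starts with the intersection torsion of Dar \cite{Dar}, and the analytic side includes the gluing formula of Lesch \cite{Les}. For isolated conical singularities the two sides were compared by Hartmann and Spreafico \cite{HS} and by Ludwig \cite{Lud}. The torsions differ by an anomaly that depends only on the link. In \cite{HS} its spectral part is a regularised sum of terms
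\begin{equation}\label{hs}
\log\frac{\mu+\alpha}{\mu-\alpha},\qquad \mu=\sqrt{\nu+\alpha^2},
\end{equation}
where $\nu$ runs over eigenvalues of the link. For cusps and fibred cusps there are results of Calegari and Venkatesh \cite{CV}, Pfaff \cite{Pfa}, Albin, Rochon and Sher \cite{ARS1,ARS2}, and M\"uller and Rochon \cite{MR1,MR2}. The arithmetic groups that these reach have rational rank one. In higher rank Matz and M\"uller \cite{MM1,MM2} defined a regularised analytic torsion $T_X$ by means of Arthur's trace formula, and its asymptotic behaviour is studied there and in \cite{Ber}. To our knowledge no formula relating $T_X$ to a combinatorial torsion has been published in higher rank. The boundary now has corners, its faces are themselves non compact, and each of them contributes continuous spectrum.

The aim of this work is to prove such a formula. Theorem \ref{main} states that
\begin{equation}\label{intro}
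\log\tau_{\rm R}(\overline X,E;\hf)=\log T_X(E)+\sum_{P\ne G}\log T_P(E).
\end{equation}
Here $\hf$ is the Eisenstein basis of the cohomology, and $P$ runs over the faces of the Borel--Serre boundary. The number $\log T_P$ is one half of the derivative at $0$ of the zeta function associated to
\[
\Str_\reg\Big[\big(\N+\tfrac12\dim\af_P\big)\,\gamma_P(\sqrt t\,\lambda_P)\,e^{-t\Delta_P}\Big].
\]
The operator $\Delta_P$ is the Laplacian on the forms on the face that are invariant under the unipotent radical, $\N$ is the degree, $\lambda_P$ is the rate of growth of a form towards infinity, and $\gamma_P(v)$ is the measure of the positive Weyl chamber under a Gaussian centred at $v$. For a compact face of codimension one this gives back the terms \eqref{hs}; see Remark \ref{rankone}. The formula is proved for generic coefficients (Definition \ref{generic}). We do not prove it for the remaining ones, which in general include the trivial representation.

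The first part of the work, Sections \ref{s2} and \ref{s3}, contains the geometry and the combinatorial side. We construct a function $\phi$ on $X$ that splits exactly, in every cusp, as a quadratic form on $\af_P$ plus the same function for the face. We then define the Eisenstein basis by restriction to the faces.

The second part, Sections \ref{s4} to \ref{s6}, is analytic. We multiply the metric of $E$ by $e^{-2\ep\phi}$. The spectrum becomes discrete, and each cusp becomes the product of a face with a harmonic oscillator. Mehler's formula then turns Arthur's truncation into an exact identity between the heat trace of $X$ and the regularised traces of its faces, Theorem \ref{gauss}.

In the third part, Sections \ref{s7} and \ref{s8}, we apply the compact Cheeger--M\"uller theorem to a large truncation of the weighted space and let $\ep\to0$. Formula \eqref{intro} is the constant term of the resulting identity.

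Several ingredients come from elsewhere. The deformation is Witten's \cite{Wit}; it was applied to torsion by Bismut and Zhang \cite{BZ}, and on cones by Ludwig \cite{Lud}. The truncation is Arthur's \cite{Ar1,Ar2}. The decomposition of the cohomology along the faces is known from the work of Harder, Schwermer \cite{Sch} and Franke \cite{Fra}. Error functions occur in a similar role in Stern's index formula \cite{Ste}. The small time estimate in Appendix \ref{app} is a form of Getzler's rescaling \cite{Get}.

\medskip
\centerline{\bf PART I}

\section{Reduction theory and the weight functions}\label{s2}

\subsection{The underlying geometry}
Let $G$ be a connected semisimple group over $\Q$, $S$ the symmetric space of $G(\R)$, $d=\dim S$, and $\Gamma\subset G(\Q)\cap G(\R)^0$ a neat arithmetic subgroup. Put $X=\Gamma\bs S$. A \emph{parabolic} is a rational parabolic subgroup, possibly $G$. For a parabolic $P$, let $U_P$ be the group of real points of its unipotent radical, $n_P=\dim U_P$, and $\Gamma_P=\Gamma\cap P$.

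Let $\af$ be the Lie algebra of a maximal $\Q$-split torus, with its Euclidean structure, and $\Pi$ the set of simple roots. The split component of $P$ is canonically the subspace $\af_P\subset\af$ on which a subset $\Pi^P\subset\Pi$ vanishes. Put $a_P=\dim\af_P$, and let $\af_P^+$ be the open positive chamber of $\af_P$. For $P\subset Q$, let $\af_P^Q$ be the orthogonal complement of $\af_Q$ in $\af_P$. Let $\one_P^Q$ and $\hat\one_P^Q$ be the characteristic functions of the open positive chamber of $\af_P^Q$ and of its open dual cone, extended to $\af_P$ by projection.

We assume that $G$ has no $\Q$-factor isogenous to $SL_2$. Equivalently $n_P\ge2$ for maximal $P$, and then
\begin{equation}\label{dim}
n_P\ge a_P+1\qquad\text{for all } P\neq G .
\end{equation}

We fix height functions $H_P:S\to\af_P$, compatible with inclusions and with conjugation by $\Gamma$, and we subtract from them a sufficiently regular truncation parameter $\mathsf T$. Put $\tilde e(P)=\{H_P=0\}$, with the induced metric. It is a homogeneous space, and the geodesic action gives $S=\tilde e(P)\times\af_P$. The \emph{face} $e(P)=\Gamma_P\bs\tilde e(P)$ fibres by nilmanifolds over the arithmetic quotient $X_P=\Gamma_PU_P\bs\tilde e(P)$ of the Levi factor. It is compact if $P$ is minimal.

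We use reduction theory in the following form (\cite[Lemma 6.4]{Ar1}; see \cite{Sap} for arbitrary arithmetic groups). Let $\pi_Q$ be the nearest point projection of $\af$ onto the cone $\{\alpha\ge0,\ \alpha\in\Pi^Q\}$. There is $C_1$ such that, for each $Q$:

\smallskip
\noindent(R) The Siegel domains $\{\alpha(H_{P_0})>-C_1,\ \alpha\in\Pi^Q\}$, with $P_0\subset Q$ minimal, cover $S$. Let $x$ lie in one of them, and let $v\in\af$, $|v|\le1$. The parabolic $P$ with $P_0\subset P\subset Q$ and $\Pi^P=\{\alpha\in\Pi^Q:\alpha(\pi_Q(H_{P_0}(x)-v))=0\}$ does not depend on $P_0$.
\smallskip

The vector $\pi_Q(H_{P_0}(x)-v)$ is the projection of $H_{P_0}(x)-v$ to $\af_P$, so it does not depend on $P_0$ either. For $v=0$ we denote it by $\mu_Q(x)$, and the parabolic by $\mathsf p_Q(x)$. Let $F^Q$ be the characteristic function of $\{\mathsf p_Q(x)=Q\}$. It has compact support on $e(Q)$.

\subsection{The weight functions}
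Let $\beta\ge0$ be an even smooth function of integral $1$, supported in the unit ball of $\af$. By (R) we may define
\[
\phi_Q(x)=\frac12\int_\af|\pi_Q(H_{P_0}(x)-v)|^2\beta(v)\,dv,\qquad f_Q=\sqrt{2\phi_Q},\qquad \phi=\phi_G,\quad f=f_G .
\]
For $P\subset Q$ let $\U_P^Q(L)$ be the set where $\mathsf p_Q(x)\subset P$ and $\alpha(\mu_Q(x))>L$ for all $\alpha\in\Pi^Q\setminus\Pi^P$.

\begin{lem}\label{weights}
\emph{(i)} $\phi_Q$ is smooth and $\Gamma_QU_Q$-invariant. For $P\subset Q$ and $(x,H)\in\tilde e(Q)\times\af_Q$ we have $\phi_P(x,H)=\phi_P(x)+\frac12|H|^2$.

\emph{(ii)} $f_Q=|\mu_Q|+O(1)$, $|\nabla\phi_Q|=f_Q+O(1)$, and $|\nabla^k\phi_Q|\le C_k(1+f_Q)$ for $k\geq1$. Where $f$ is large, $|\nabla f|\ge\frac12$ and all derivatives of $f$ of positive order are bounded.

\emph{(iii)} There is $L_0$ such that $\phi_Q=\phi_P$ on $\U_P^Q(L_0)$. This set is $\Gamma_PU_P$-invariant, and it is disjoint from its translates by the elements of $\Gamma_QU_Q$ outside $P$. It contains the ball of radius $cL$ around each point of $\U_P^Q(L_0+L)$.
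\end{lem}

\begin{proof}
Part (i) holds because $\beta$ is even. The function $\frac12|\pi_Q|^2$ has the $1$-Lipschitz gradient $\pi_Q$. So its convolution with $\beta$ has gradient $\pi_Q+O(1)$ and bounded higher derivatives. The map $H_{P_0}$ is a Riemannian submersion, and by homogeneity its derivatives of positive order are bounded. This gives (ii).

For (iii), $P$ is the only parabolic of its type that contains $\mathsf p_Q(x)$. By (R) this parabolic is locally constant where the roots in $\Pi^Q\setminus\Pi^P$ are positive on $\mu_Q$, and $\mu_Q$ is $1$-Lipschitz. Where these roots exceed $L_0$, the corresponding constraints are inactive in the projections, so that $\pi_Q$ may be replaced by $\pi_P$.
\end{proof}

On $X$ the function $f$ is proper, $\vol\{f\ge R\}=O(e^{-cR})$, and $\{f\le R\}$ is covered by $O(R^C)$ unit balls. The heights of maximal parabolics are bounded above by $C(1+f)$. For large $R$ the manifolds $\{f\le R\}$ are identified by the gradient flow, and we call any of them $\overline X$. Since $f$ is a smoothing of the distance from $\{F^G=1\}$, this is the Borel--Serre compactification with its corners rounded \cite{Sap}.

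\subsection{Truncation}
Let $u=(u_P)_{P\subset Q}$ be a $\Gamma_Q$-equivariant family of functions on $\tilde e(Q)$, with $u_P$ invariant under $\Gamma_PU_P$. Put
\[
\Lambda^Qu=\sum_{P\subset Q}(-1)^{a_P-a_Q}\hat\one_P^Q(H_P)\,u_P .
\]
The sum is locally finite. By Langlands' combinatorial lemma \cite[Lemma 1.5]{Ar2} and by \cite[\S\S6--7]{Ar1},
\begin{align}
u_Q&=\sum_{P\subset Q}\one_P^Q(H_P)\,\Lambda^Pu,\label{inv}\\
\Lambda^Qu&=\sum_{P_1\subset P_2\subset Q}F^{P_1}\,\varsigma_{P_1}^{P_2}(H_{P_1})\sum_{P_1\subset P\subset P_2}(-1)^{a_P-a_Q}u_P .\label{arthur}
\end{align}
Here $\varsigma_{P_1}^{P_2}$ is the characteristic function of a cone in $\af_{P_1}^Q$, with $\varsigma_{P_1}^{P_2}\le\one_{P_1}^{P_2}$ and $\varsigma_{P_1}^Q=\one_{P_1}^Q$. If $P_1\ne Q$, then at each point $H$ of this cone some $\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}$ satisfies $\alpha(H)\ge c|H|$.

A \emph{box} of type $(P_1,P_2)$ is the subset of $\Gamma_{P_1}\bs\tilde e(Q)$ where $F^{P_1}\varsigma_{P_1}^{P_2}=1$ and $H_{P_1}$ lies in a given cube of a fixed unit grid. Its \emph{height} is the norm of the centre of the cube. Up to $\Gamma_Q$ there are $O(h^C)$ boxes of height at most $h$. For $P_1\subset P\subset P_2$ we have $\mathsf p_P=P_1$ and $\mu_P=H_{P_1}$ on the box, and its image in $\af_P^Q\times X_P$ has bounded diameter. The boxes with $P_2=Q$ tile $e(Q)$.

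\subsection{Short elements}
We give $\Gamma_PU_P$ the Haar measure in which $\Gamma_P$ has covolume $1$. For a box $B$ and $P_1\subset P\subset P_2$, put
\[
m_P(B,r)=\int_B\operatorname{meas}\{g\in\Gamma_PU_P\setminus\{1\}:\dist(x,gx)\le r\}\,dx .
\]

\begin{lem}\label{short}
There is $r_0>0$ with the following properties.

\emph{(i)} If $g\in\Gamma_PU_P$ moves $x$ by $\ell\le r_0$, then $g=\exp Y$ with $Y$ nilpotent and $|Y|_x\le C\ell$.

\emph{(ii)} $m_P(B,r)\le Cr^{n_P}e^{Cr}$ for all $r$.

\emph{(iii)} For $r\le r_0$ we have $m_G(B,r)\le Cr^{3/2}$, and
\begin{equation}\label{shell}
\int_{R\le f\le R+4}\#\{g\in\Gamma\setminus\{1\}:\dist(x,gx)\le r\}\,dx\le Cr^{3/2}|\log r|^C(1+rR)^C .
\end{equation}
\end{lem}

\begin{proof}
(i) In a faithful rational representation, $g$ has the characteristic polynomial of an element of $\Gamma$, and its eigenvalues have modulus close to $1$. By Kronecker's theorem and neatness, $g$ is unipotent. A unipotent element close to the stabiliser of $x$ is close to $1$. Its logarithm is isotropic for the Killing form, so the two Cartan components of $Y$ have the same length. Hence $|Y|_x\le C\ell$.

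(ii) An orbit of $U_P$ meets a ball of radius $r$ in measure at most $Cr^{n_P}e^{Cr}$. Let $b$ be a unit ball in $X_P$. The number of elements of $\pi_1(X_P)$ that move a lift of some point of $b$ by at most $r$ is at most $Ce^{Cr}/\vol(b)$. Multiply the two bounds and integrate.

(iii) The box lies in a Siegel set, at a height $H\in\af$, and has volume $O(e^{-2\rho(H)})$. The vectors $Y$ in (i) lie in a fixed lattice, and their root components satisfy $|Y_\eta|\le Cre^{\eta(H)}$. For small $r$ only positive roots occur. Counting roots with multiplicity, we get
\[
m_G(B,r)\le C\prod_{\eta>0}\big(e^{-\eta(H)}+r\big).
\]
Moreover $m_G(B,r)=0$ unless $e^{-\eta(H)}\le Cr$ for some $\eta>0$. If this $\eta$ is simple, two factors are $O(r)$ by \eqref{dim}. Otherwise $\eta$ is a sum of two positive roots, and one of them gives a further factor $O(r^{1/2})$.

Suppose that exactly $k\ge1$ simple roots exceed $|\log r|$ at $H$. Then the product is $O(r^{k+1})$ by \eqref{dim}. The number of such boxes with $|H|=R+O(1)$ is $O(R^{k-1}|\log r|^C)$, and there are $O(|\log r|^C)$ boxes with $k=0$. This gives \eqref{shell}.
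\end{proof}

\section{The Eisenstein basis and the Reidemeister torsion}\label{s3}

\subsection{Forms on the faces}
Let $V$ be a finite dimensional complex representation of $G$. Let $E$ be the associated flat bundle with its canonical (Matsushima--Murakami) metric, which induces a flat metric on $\det E$. All forms take values in $E$, and $\N$ denotes their degree.

Using $S=\tilde e(P)\times\af_P$ and the flat connection, we identify the forms on all the slices $\{H_P=H\}$. The inner product times the volume density on such a slice is then $\langle e^{2\lambda_P(H)}\,\cdot\,,\cdot\rangle$. The $\lambda_P(H)$ are commuting, self-adjoint, invariant endomorphisms. Explicitly, $-\lambda_P$ is the action of $\af_P$ on $\Lambda\mathfrak u_P^*\otimes V$ plus the half sum $\rho_P$ of the roots of $\mathfrak u_P$. We regard $\lambda_P$ as $\af_P$-valued, and call its eigenvalues \emph{weights}.

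Let $\Delta_P$ be the Hodge Laplacian on the $\Gamma_PU_P$-invariant forms on $\tilde e(P)$. These are the forms on $X_P$ with values in the flat bundle $\Lambda\mathfrak u_P^*\otimes V$. The Lie algebra differential of $\mathfrak u_P$ and its adjoint commute with the Levi factor. Hence
\begin{equation}\label{kostant}
\Delta_P=\Delta_{X_P}+\Box_P,
\end{equation}
where $\Box_P\geq 0$ is Kostant's Laplacian \cite{Kos}, and all these operators commute with $\lambda_P$. Let $\Ha_P$ be the $L^2$ kernel of $\Delta_P$. Let $\Ha_P^+$ be the sum of its weight spaces with weight in $\af_P^+$; thus $\Ha_G^+=\Ha_G$. Put $\Ha^+=\bigoplus_P\Ha_P^+$, where $P$ runs over the $\Gamma$-classes of parabolics.

\begin{defi}\label{generic}
We call $V$ \emph{generic} if, for every parabolic $P$:
\begin{itemize}
\item[(a)] the elements of $\Ha_P$ are cusp forms on $X_P$;
\item[(b)] no weight occurring in $\Ha_P$ is annihilated by a root in $\Pi\setminus\Pi^P$.
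\end{itemize}
\end{defi}

\begin{lem}\label{hyper}
Every irreducible $V$ whose highest weight avoids a finite union of hyperplanes, independent of $\Gamma$, is generic. For $G=SL_3$ it suffices that the highest weight be regular and that $V\not\cong V^*$.
\end{lem}

\begin{proof}
Let $\varpi$ be the highest weight. By \cite{Kos}, the constituents of $\ker\Box_P$ have highest weights $w(\varpi+\rho)-\rho$, and their weights are the restrictions of $-w(\varpi+\rho)$ to $\af_P$. So (b) holds off finitely many hyperplanes. If $\varpi$ is regular, these highest weights are regular for the Levi factor. For regular highest weight, square integrable harmonic forms are cuspidal, by the theorems of Vogan--Zuckerman and Wallach; see \cite[\S2]{Sch}. For $SL_3$, condition (b) can fail only if a coordinate of $\varpi+\rho$ vanishes, that is, if $V\cong V^*$.
\end{proof}

From now on $V$ is generic.

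\subsection{The basis}
By Borel \cite[Theorem 5.2]{Bor}, rapidly decreasing forms compute the cohomology with compact supports of $X_P$. Apply this to $\star\omega$, for $\omega\in\Ha_P$. We get $\omega=\omega_0+d^*\eta$, with $\eta$ rapidly decreasing and $\omega_0$ coclosed and compactly supported. The form $\omega_0$ is unique up to $d^*$ of a compactly supported form. Cutting off $\eta$, we may choose $\omega_0$ as close to $\omega$ in $L^2$ as we wish. If $\omega$ has a given weight, we may choose $\omega_0$ of the same weight. Define
\[
\res:H^\bullet(X;E)\to\Ha^+,\qquad \langle\res[u],\omega\rangle=\langle u|_{e(P)},\omega_0\rangle_{L^2(e(P))}\quad(\omega\in\Ha_P^+).
\]
We shall see in Proposition \ref{harm} that $\res$ is an isomorphism.

\begin{defi}
An \emph{Eisenstein basis} $\hf$ is the preimage under $\res$ of a graded orthonormal basis of $\Ha^+$. We write $\tau_{\rm R}(\overline X,E;\hf)$ for the Reidemeister torsion in this basis. The convention is the one in which the cochain complex $\Z\xrightarrow{\,n\,}\Z$, in degrees $0$ and $1$, has torsion $|n|$.
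\end{defi}

The name is explained by the formula for constant terms: when the Eisenstein series built on $\Ha_P^+$ converge, they invert $\res$. We do not use this fact.

\medskip
\centerline{\bf PART II}

\section{The deformed Laplace operators}\label{s4}

Let $0\le\ep\le1$ and $P\subset Q$. On $\tilde e(Q)$ we multiply the metric of $E$ by $e^{-2\psi}$, with $\psi=\ep\phi_P$. Equivalently, we keep the metric and replace $d$ by $e^{-\psi}de^{\psi}$. Let $D$ be the sum of this operator and its adjoint. It differs from the undeformed operator by an endomorphism of norm $|\nabla\psi|$. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
D^2=\nabla^*\nabla+|\nabla\psi|^2+O(1+|\nabla\psi|+|\nabla^2\psi|)\ \ge\ \nabla^*\nabla+\tfrac12\ep^2f_P^2-C ,
\end{equation}
with $C$ independent of $\ep$, by Lemma \ref{weights}. Let $\tilde K_t$ be the heat kernel of $D^2$ on $\tilde e(Q)$. It is dominated by $e^{Ct}$ times the scalar heat kernel \cite{HSU}. Hence, by \cite{LY},
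\begin{equation}\label{gaussbd}
|\tilde K_t(x,y)|\le Ct^{-d/2}e^{-c\dist(x,y)^2/t},\qquad t\le1 .
\end{equation}

Let $\Delta_P^Q(\ep)$ be $D^2$ acting on the $\Gamma_PU_P$-invariant forms, and put $\Delta_Q(\ep)=\Delta_Q^Q(\ep)$. The diagonal of the heat kernel of $\Delta_P^Q(\ep)$ is
\begin{equation}\label{kP}
k_P^Q(t,x)=\int_{\Gamma_PU_P}g\,\tilde K_t(g^{-1}x,x)\,dg .
\end{equation}
We also regard $\Delta_P^Q(\ep)$ as an operator on the base $\af_P^Q\times X_P$. The base has bounded curvature, and \eqref{weitz} holds on it. Integrals of $k_P^Q$ over subsets of the base are taken over their preimages in $\Gamma_P\bs\tilde e(Q)$.

\begin{lem}\label{local}
Let $\Delta$ be one of these operators, possibly lifted to a covering of the base. Let $k$ be the diagonal of its heat kernel, $B$ a subset of a unit ball, and $\varrho\ge\frac14$. For all $t>0$:

\emph{(i)} $\int_B\tr k\le C(1+t^{-d/2})$.

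\emph{(ii)} If a second such operator agrees with $\Delta$ on the $\varrho$-neighbourhood of $B$, then $\int_B|k-k'|\le Ce^{-c\varrho^2/t}$.

\emph{(iii)} If $\Delta\ge m^2$ on forms supported in that neighbourhood, then $\int_B\tr k\le C(1+t^{-d/2})e^{-m^2t/2}+Ce^{-c\varrho^2/t}$.
\end{lem}

\begin{proof}
For $t\le1$, part (i) follows from domination, the bound $C/\vol B(x,\sqrt t)$ for the scalar kernel \cite{LY}, and volume comparison. For $t\geq1$ the left side decreases. In particular $\Tr(\one_B(1+\Delta)^{-d})\le C$.

For (ii) we use finite propagation speed as in \cite{CGT}. Write $e^{-t\Delta}=F_1(\sqrt\Delta)+F_2(\sqrt\Delta)$, with $\hat F_1$ supported in $(-\varrho,\varrho)$ and $|F_2(z)|\le C(1+z^2)^{-d}e^{-c\varrho^2/t}$. On $B$ the first term is the same for the two operators.

For (iii), use the argument of (ii) to compare $\Delta$ with its Dirichlet realisation on the neighbourhood. The latter satisfies (i) and is bounded below by $m^2$.
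\end{proof}

\begin{lem}\label{poincare}
Let $P\subset P'\subset Q$ with $a_P=a_{P'}+1$, and $L\geq L_0$. Let $\omega$ be a form on $\Gamma_PU_{P'}\bs\tilde e(Q)$, compactly supported in $\U_P^{P'}(L)$, whose average over $U_P$ vanishes. Then $\|\omega\|^2\le Ce^{-2L}(\|D\omega\|^2+\|\omega\|^2)$.
\end{lem}

\begin{proof}
Regard forms as vector valued functions on the group. The fibres over $\af_P^Q\times X_P$ are copies of a fixed compact nilmanifold. Over $\U_P^{P'}(L)$ their metric is at most $Ce^{-2L}$ times a fixed one. The Poincar\'e inequality on the fibres gives $\|\omega\|^2\le Ce^{-2L}\|\omega\|_{H^1}^2$, and we conclude by \eqref{weitz}.
\end{proof}

Averaging over $U_P$ is an orthogonal projection that commutes with the operator defined by $\phi_P$.

\begin{lem}\label{fredholm}
For $\ep=0$, the operator $\Delta_Q$ is Fredholm, and $\Delta_P^Q$ is invertible for $P\ne Q$.
\end{lem}

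\begin{proof}
We use induction on $Q$, starting from the minimal parabolics, whose faces are compact. Let $P\subsetneq Q$. On the forms of weight $\lambda\in\af_P$, the operator $\Delta_P^Q$ is unitarily equivalent to $-\partial_H^2+|\lambda^Q|^2+\Delta_P$, where $\lambda^Q$ is the component in $\af_P^Q$. By induction $\Delta_P$ is Fredholm. If it has a kernel in this weight, then $\lambda^Q\ne0$ by (b). So $\Delta_P^Q$ is invertible.

Now write $1=\sum\chi_i^2$ on $X_Q$, where the $\chi_i$ are Lipschitz functions of $\mu_Q$ with gradient $O(1/L)$. One of them has compact support, and each other one is supported where some $\alpha\in\Pi^Q$ exceeds $L$. On a form supported in $\U_P^Q(L)$, with $P$ maximal in $Q$, split off the average over $U_P$. By the first step and Lemma \ref{poincare}, $\Delta_Q\ge c$ on such forms for large $L$. The error of localisation is $O(L^{-2})$. So $\Delta_Q\geq c/2$ outside a compact set.
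\end{proof}

\section{The regularised traces}\label{s5}

Let $A$ be a function of $\N$ and $\lambda_Q$. Following Arthur, and Matz and M\"uller, we put
\begin{equation}\label{trreg}
\Tr_\reg\big(Ae^{-t\Delta_Q(\ep)}\big)=\int_{e(Q)}\Lambda^Q\tr(Ak^Q),\qquad k^Q=(k_P^Q)_{P\subset Q}.
\end{equation}
We write $\Str_\reg$ and $\str$ when the sign $(-1)^\N$ is inserted. All the estimates of this section are uniform in $\ep$.

\subsection{Convergence}

\begin{prop}\label{tail}
Expand $\Lambda^Q\tr(Ak^Q)$ by \eqref{arthur}. The sum, over the boxes of height at least $h\geq1$, of the integrals of the absolute values of the inner alternating sums is at most
\[
C|A|\Big((1+t^{-d-1})e^{-ch}+(1+t)^Ce^{-ch^2/t}\Big).
\]
Hence \eqref{trreg} converges absolutely and is continuous in $(t,\ep)\in(0,\infty)\times[0,1]$.
\end{prop}

\begin{proof}
Take a box $B$ of type $(P_1,P_2)$ and of large height $h$. Choose $\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}$ with $\alpha(H_{P_1})\ge ch$ on $B$. Group the parabolics between $P_1$ and $P_2$ in pairs $P\subset P'$, with $\Pi^{P'}=\Pi^P\cup\{\alpha\}$. The two have opposite signs in \eqref{arthur}, so it suffices to bound $\int_B|k_{P'}^Q-k_P^Q|$.

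Let $\Delta'$ be the operator on $\Gamma_PU_{P'}\bs\tilde e(Q)$ defined by $\phi_P$, and $k'$ the diagonal of its heat kernel. By Lemma \ref{weights}(iii) and Lemma \ref{local}(ii), $\int_B|k_{P'}^Q-k'|\le Ce^{-ch^2/t}$.

The difference $k'-k_P^Q\ge0$ is the diagonal of $e^{-t\Delta'}$ on the forms of average zero. Choose $U_P$-invariant cut off functions $\chi\prec\chi'$, equal to $1$ on $B$ and supported at bounded distance from it. Apply Lemma \ref{poincare} to $\chi e^{-t\Delta'/2}\omega$, for $\omega$ in an orthonormal basis of these forms. We get
\[
\int_B\tr(k'-k_P^Q)\le Ce^{-ch}\Tr\big(\chi'(1+\Delta')e^{-t\Delta'}\chi'\big)\le C(1+t^{-d-1})e^{-ch}.
\]
Now sum over the boxes. Continuity follows by dominated convergence, since the kernels depend continuously on $(t,\ep)$ on compact sets.
\end{proof}

\subsection{Large time}

\begin{prop}\label{large}
For small $\ep\ge0$ and $1\le t\le\ep^{-5/4}$,
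\[
\Tr_\reg\big(Ae^{-t\Delta_Q(\ep)}\big)=\Tr(A|\Ha_Q)+O\big(|A|(t^{-2}+\ep^{1/2})\big).
\]
\end{prop}

\begin{proof}
Put $h=t^{2/3}$. By Proposition \ref{tail} the boxes of height at least $h$ contribute $O(t^{-2})$. On the $h$-neighbourhood of the other boxes, $|\nabla\psi|\le C\ep h\le C\ep^{1/6}$. So, by Lemmas \ref{fredholm} and \ref{local}(iii), all the terms with $P\ne Q$ contribute $O(t^{-2})$.

It remains to integrate $\tr(Ak_Q^Q)$ over $\{|\mu_Q|\le h+O(1)\}$. Flatten $\psi$ beyond height $Ch$, so that $|\nabla\psi|\le C\ep\min(1+f_Q,h)$ everywhere. By Lemma \ref{local}(ii) this changes the integral by $O(t^{-2})$. The new $D$ is within $O(\ep^{1/6})$ of the undeformed one. So it has exactly $\dim\Ha_Q$ eigenvalues near $0$, and the rest of its spectrum is bounded away from $0$. That rest contributes $O(h^Ce^{-ct})$.

The elements of $\Ha_Q$ are rapidly decreasing, so $\|D\omega\|\le C\ep\|\omega\|$ on $\Ha_Q$. Hence the small eigenvalues of $D$ are $O(\ep)$, and their eigenspace is within $O(\ep)$ of $\Ha_Q$. It contributes $\Tr(A|\Ha_Q)+O(\ep^2t+\ep+h^{-3})$.
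\end{proof}

\subsection{Small time}
Let $\vartheta^{\rm id}(t,x)=\str(\N\tilde K_t(x,x))$, for $P=Q=G$. For $t\le1$ the local heat expansion gives
\begin{equation}\label{id}
\vartheta^{\rm id}(t,x)=\sum_{0\le j\le d/2}\vartheta_j(x)\,t^{j-d/2}+O\big((1+f)^Ct^{1/2}\big),\qquad|\vartheta_j|\le C(1+f)^C .
\end{equation}
To see the polynomial bounds, rescale by $1+f(x)$ when $t\le(1+f(x))^{-2}$, and use \eqref{gaussbd} otherwise. All the terms are continuous in $\ep$, and they are integrable over $X$.

\begin{prop}\label{small}
Let $0<\sigma\le t\le1$. Then
\[
\int_X\big|\Lambda^G\str(\N k^G)-\vartheta^{\rm id}\big|\le Ct^{1/5}.
\]
For $Q\ne G$, $j\in\{0,1\}$ and $v\in\af_Q$,
\[
\int_{e(Q)}\Big|\Lambda^Q\str\big(\N^je^{-|\sqrt\sigma\lambda_Q-v|^2}k^Q\big)\Big|\le Ct^{(n_Q-j)/2-1/10}e^{-|v|^2/2}.
\]
\end{prop}

\begin{proof}
Take $h=1+C|\log t|$ with $C$ large. The boxes of height at least $h$ are negligible, by Proposition \ref{tail}, \eqref{gaussbd} and the decay of the volume. There are $O(h^C)$ other boxes. On each of them we estimate every $k_P^Q$ separately, by \eqref{kP}. The elements $g$ that move $x$ by more than $r_0$ contribute $O(e^{-c/t})$, by \eqref{gaussbd} and Lemma \ref{short}(ii).

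By Lemma \ref{short}(i), Lemma \ref{getzler} applies to the other elements. The operators $\N$ and $\lambda_Q$ lie in the filtration step $\mathcal F_1$ of Appendix \ref{app}. So $\|\N\|_t\le Ct^{-1/2}$ and $\|\sqrt\sigma\lambda_Q\|_t\le C$, and therefore
\[
\big\|e^{-|\sqrt\sigma\lambda_Q-v|^2}\big\|_t\le Ce^{-|v|^2+C|v|}\le Ce^{-|v|^2/2}.
\]
By Lemma \ref{short}, the integral of $e^{-c\dist(x,gx)^2/t}$ over $x\in B$ and $g\neq1$ is $O(t^{n_P/2})$ if $P\ne G$, and $O(t^{3/4})$ if $P=G$. Since $n_P\ge\max(n_Q,2)$ for $P\neq G$, both bounds follow.
\end{proof}

\subsection{The analytic torsion and the anomaly}
Let $\theta$ be a function on $(0,\infty)$ with an expansion in powers of $t$ at $0$, up to a positive power, and with limit $\theta(\infty)$. With $C_E$ Euler's constant, put
\[
\M_s[\theta]=\frac d{dz}\Big|_{z=0}\frac1{\Gamma(z)}\int_0^st^{z-1}\theta(t)\,dt,\qquad
\M[\theta]=\lim_{s\to\infty}\big(\M_s[\theta]-(\log s+C_E)\theta(\infty)\big).
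\]
So $\M[\theta]$ is the derivative at $0$ of the zeta function of $\theta-\theta(\infty)$. For $v\in\af_P$ put
\[
\gamma_P^Q(v)=\pi^{-(a_P-a_Q)/2}\int_{\af_P^Q}\one_P^Q(H)\,e^{-|H-v^Q|^2}dH,\qquad\gamma_P=\gamma_P^G,
\]
where $v^Q$ is the component of $v$ in $\af_P^Q$.

\begin{defi}\label{defT}
With $\Delta_P=\Delta_P(0)$, we set
\[
\theta_P(t)=\Str_\reg\Big[\big(\N+\tfrac{a_P}2\big)\gamma_P(\sqrt t\,\lambda_P)\,e^{-t\Delta_P}\Big],\qquad\log T_P(E)=\tfrac12\M[\theta_P].
\]
The \emph{analytic torsion} of $X$ is $T_X(E)=T_G(E)$.
\end{defi}

These numbers exist. By Proposition \ref{small}, $\theta_G=\int_X\vartheta^{\rm id}+O(t^{1/5})$ as $t\to0$, and $\theta_P=O(t^{2/5})$ for $P\ne G$. By Proposition \ref{large} and (b), $\theta_P=\theta_P(\infty)+O(t^{-2})$ as $t\to\infty$, with
\begin{equation}\label{infty}
\theta_P(\infty)=\Str\big(\N+\tfrac{a_P}2\,\big|\,\Ha_P^+\big).
\end{equation}

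\section{The Gaussian trace formula}\label{s6}

For $\ep>0$ put $\sigma=\tanh(\ep t)/\ep$. Then $\sigma\le t$ and $\coth(\ep t)=1/(\ep\sigma)$.

\begin{theo}\label{gauss}
For $\ep>0$ the operator $e^{-t\Delta_Q(\ep)}$ is of trace class. For every $y\in\R$ and every function $A$ of $\lambda_Q$,
\[
\Tr\big(Ay^\N e^{-t\Delta_Q(\ep)}\big)=\sum_{P\subset Q}\Big(\frac{e^{\ep t}+ye^{-\ep t}}{2\sinh\ep t}\Big)^{a_P-a_Q}\Tr_\reg\big(Ay^\N\gamma_P^Q(\sqrt\sigma\,\lambda_P)\,e^{-t\Delta_P(\ep)}\big),
\]
where $P$ runs over $\Gamma_Q$-classes.
\end{theo}

\begin{proof}
We write the proof for $Q=G$; in general only the notation changes. Let $P'\subset P$, and consider the forms on which $\lambda_P=\lambda$. By Lemma \ref{weights}(i), the complex defining $\Delta_{P'}^G(\ep)$ is the tensor product of two complexes. One defines $\Delta_{P'}^P(\ep)$. The other is the de Rham complex of $\af_P$ with the weight $e^{2\langle\lambda,H\rangle-\ep|H|^2}$. The Laplacian of the latter is unitarily equivalent to
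\[
-\partial_H^2+|\ep H-\lambda|^2+\ep(2\N-a_P).
\]
By Mehler's formula, we have the equality of densities on $\tilde e(P)\times\af_P$
\begin{equation}\label{mehler}
\tr(y^\N k_{P'}^G)=\Big(\frac{e^{\ep t}+ye^{-\ep t}}{2\sinh\ep t}\Big)^{a_P}\tr\big(y^\N g_P(H)\,k_{P'}^P\big),\qquad
g_P(H)=\Big(\frac{\ep^2\sigma}\pi\Big)^{a_P/2}e^{-\sigma|\lambda_P-\ep H|^2}.
\end{equation}
Insert this in \eqref{inv} and integrate over $X$. Each term converges absolutely by Proposition \ref{tail}, and $\int_{\af_P^+}g_P(H)\,dH=\gamma_P(\sqrt\sigma\lambda_P)$.
\end{proof}

\begin{corol}\label{sigma}
For every function $A$ of $\lambda_Q$, we have $\Str_\reg(Ae^{-t\Delta_Q(\ep)})=\Str_\reg(Ae^{-\sigma\Delta_Q(0)})$.
\end{corol}

\begin{proof}
Take $y=-1$, so that the factors in brackets equal $1$. Let $A$ be the projection on a weight space. By the McKean--Singer argument the left side of the trace formula is an integer independent of $t$. It is continuous in $\ep>0$, hence constant. By induction on $Q$, the term $P=Q$ therefore depends on $(t,\ep)$ only through $\sigma$. Now let $\ep\to0$ with $\sigma$ fixed.
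\end{proof}

Put $\vartheta=\str(\N k_G^G)$. For $R>0$ define
\begin{align*}
\theta_{P,R}(t,\ep)&=\int_{(e(P)\times\af_P^+)\cap\{f\le R\}}\Lambda^P\str\big((\N+\tfrac{a_P}2)\,g_P(H)\,k^P\big),\\
\chi_{P,R}(t,\ep)&=\int_{(e(P)\times\af_P^+)\cap\{f\le R\}}\Lambda^P\str\big(g_P(H)\,k^P\big).
\end{align*}
On the oscillator factor the supertrace of $\N$ is $\frac{a_P}2(1-\coth\ep t)$. So, applying $y\partial_y$ to \eqref{mehler} at $y=-1$ and using \eqref{inv}, we obtain
\begin{equation}\label{split}
\int_{f\le R}\vartheta=\sum_P\theta_{P,R}(t,\ep)-\frac12\coth(\ep t)\sum_Pa_P\,\chi_{P,R}(t,\ep).
\end{equation}

\medskip
\centerline{\bf PART III}

\section{The truncated manifold}\label{s7}

\subsection{The compact theorem}
Fix $\ep>0$, and let $R$ be large. Put $X_R=\{f\le R+3\}$ and $W=\partial X_R$. The flow of $\nabla f/|\nabla f|^2$ and the flat connection trivialise $\{R\le f\le R+3\}$. We modify the metrics of $X$ and $E$ on $\{f\geq R+1\}$ so that they are products on $\{f\ge R+2\}$, with $f$ as normal coordinate. For $E$ we use the metrics of nearby level sets, so that the metric of $\det E$ stays flat. By Lemma \ref{weights}(ii), this can be done with bounds for the geometry of the $\Gamma$-covering that are independent of $R$.

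We take for $\psi$ a function of $f$ that equals $\ep f^2/2$ for $f\le R+1$ and is affine of slope $s=\ep R$ for $f\ge R+2$. In between we require $\psi'\asymp s$, with bounded higher derivatives. Let $\Delta_R$ be the Laplacian for the weight $e^{-2\psi}$ with absolute boundary conditions, and $T(X_R)$ its analytic torsion.

After conjugation by $e^{-\psi}$, the normal components satisfy the Dirichlet condition. The tangential components satisfy a Robin condition, which adds the non negative term $s\|\omega\|_W^2$ to the quadratic form. So \eqref{weitz} and Lemma \ref{local} hold for $\Delta_R$. Also $\chi(W)=0$, by the Gauss--Bonnet theorem, since $W$ has bounded curvature and its volume tends to $0$.

We use two results of Br\"uning and Ma. For product metrics near the boundary and a flat metric on $\det E$, the logarithms of the analytic and Reidemeister torsions differ by $\frac14\operatorname{rk}(E)\chi(W)\log2$ \cite{BM2}; the Reidemeister torsion is taken here in an orthonormal basis of harmonic forms. Multiplying the metric of $E$ by $e^{-2\psi}$ changes this difference by fixed multiples of the integrals of $\psi$ against the Euler forms of $X_R$ and $W$ \cite{BM1}. These integrals are $O(\ep)$, uniformly in $R$. So, for any graded basis $\hf$ of $H^\bullet(X;E)$,
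\begin{equation}\label{cm}
\log T(X_R)=\log\tau_{\rm R}(\overline X,E;\hf)+\sum_q(-1)^q\log\vol(\hf_q)+O(\ep).
\end{equation}
Here $\vol(\hf_q)^2$ is the Gram determinant of the harmonic representatives of $\hf_q$.

\subsection{Removing the boundary}

\begin{prop}\label{boundary}
Fix $\ep>0$ and $t_1\ge1$. As $R\to\infty$, $\Tr e^{-t\Delta_R}\to\Tr e^{-t\Delta_G(\ep)}$ in each degree and for each $t>0$, and
\[
\M_{t_1}\big[\Str(\N e^{-t\Delta_R})\big]-\M_{t_1}\Big[\int_{f\le R}\vartheta\Big]\longrightarrow0 .
\]
\end{prop}

\begin{proof}
Constants may now depend on $\ep$ and $t_1$. Let $1/R\le t\le t_1$. On $\{f\le R/2\}$ the two heat kernels agree up to $O(R^{-\infty})$ in local trace, by Lemma \ref{local}(ii). On $\{R/2\le f\le R+3\}$ both are $O(R^{-\infty})$, by \eqref{weitz} and Lemma \ref{local}(iii). This proves the first assertion and disposes of these values of $t$.

Let $t\le1/R$. Errors $O(R^Ce^{-c/t})$ are now negligible. Up to such errors the two kernels agree on $\{f\le R\}$. It remains to show that the collar $\{f\ge R\}$ of $X_R$ contributes $o(1)$ to $\M_{1/R}$.

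On $\{R\le f\le R+\frac52\}$ we may replace $X_R$ by the manifold obtained by attaching an infinite cylinder, with $\psi$ affine on it. Write the heat kernel as a sum over $\Gamma$. The term $g=1$ has an expansion like \eqref{id}, with polynomial bounds in $R$, and the collar has volume $O(e^{-cR})$. So this term contributes $o(1)$.

By Lemma \ref{short}(i), an element $g$ that moves $x$ by $\ell\le cr_0$ is $O(\ell)$-close to the identity in the $C^1$ sense near $x$. So Lemma \ref{getzler} applies in the modified metric. Together with \eqref{shell}, it bounds the sum of the terms $g\ne1$ by
\begin{equation}\label{collar}
Ct^{-1/2}\,t^{3/4}|\log t|^C(1+R\sqrt t)^Ce^{-ct\ep^2R^2}+CR^Ce^{-c/t}\le Ct^{1/5}+CR^Ce^{-c/t}.
\end{equation}
The integral of this against $dt/t$ over $(0,1/R)$ tends to $0$.

On $\{f\ge R+\frac52\}$ we may replace $X_R$ by the product of $W$ with a half line. Since $\chi(W)=0$, the contribution of this region to $\Str(\N e^{-t\Delta_R})$ is $b(t)\Str(\N e^{-t\Delta_W})$. Here $b(t)$ is the integral over an interval of the difference of the Robin and Dirichlet heat kernels of $-\partial^2+s^2$. The Robin kernel lies between the Dirichlet and Neumann kernels, so $|b(t)|\le e^{-ts^2}$. Up to $O(e^{-c/t})$, $b(t)$ is a smooth function of $s\sqrt t$. Now write the heat kernel of $W$ as a sum over $\Gamma$. As before, the term $g=1$ contributes $o(1)$, and the other terms satisfy \eqref{collar}.
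\end{proof}

\subsection{The harmonic forms}
From now on $t_1=\ep^{-5/4}$. We write $a\approx b$ if $\lim_{\ep\to0}\limsup_{R\to\infty}|a-b|=0$. Put
\[
u=\sum_Pa_P\Str(1|\Ha_P^+).
\]

\begin{prop}\label{harm}
The map $\res$ is an isomorphism. Moreover
\begin{equation}\label{nosmall}
\int_{t_1}^\infty\big(\Tr e^{-t\Delta_R}-\dim\ker\Delta_R\big)\frac{dt}t\approx0 ,
\end{equation}
and there is a constant $c_1$ such that, for an Eisenstein basis,
\begin{equation}\label{volumes}
\sum_q(-1)^q\log\vol(\hf_q)\approx\frac{c_1}\ep+\frac u4\log\frac\pi\ep .
\end{equation}
\end{prop}

\begin{proof}
Apply Theorem \ref{gauss} with $y=1$ and $t=t_1$. As $\ep\to0$ we have $\coth(\ep t_1)\to1$ and $\sigma\to\infty$. By Propositions \ref{large} and \ref{boundary} and by (b),
\begin{equation}\label{count}
\Tr e^{-t_1\Delta_R}\approx\dim\Ha^+ .
\end{equation}

We now work with $d$ and the weighted inner product $\langle\,,\rangle_\psi$. Choose an orthonormal basis of $\Ha^+$ of forms of pure degree and weight. Let $\omega\in\Ha_P^+$ be an element of this basis, of weight $\lambda$. Pull it back to $e(P)\times\af_P$, and put
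\[
Z_\omega^2=\int_{\af_P}e^{2\langle\lambda,H\rangle-\ep|H|^2}dH=\Big(\frac\pi\ep\Big)^{a_P/2}e^{|\lambda|^2/\ep}.
\]
Consider the region of the points $(x,H)$ with $f_P(x)\le\ep^{-3/4}$ and $|H-\lambda/\ep|\le\ep^{-3/4}$. On it $\mu_G=\lambda/\ep+O(\ep^{-3/4})$. Since $\lambda\in\af_P^+$, Lemma \ref{weights}(iii) shows that the region embeds in $X$, and that $\phi=\phi_P$ on it. Different pairs $(P,\lambda)$ give disjoint regions. Let $v_\omega$ be $Z_\omega^{-1}\omega$, cut off to this region.

The pull back of $\omega$ is closed, and its weighted codifferential is $2\ep\,\iota_{\nabla\phi_P(x)}\omega$. The form $\omega$ is rapidly decreasing, and the Gaussian has width $\ep^{-1/2}$. Hence the $v_\omega$ are orthonormal up to $o(1)$, and $\|Dv_\omega\|_\psi=O(\ep)$. So $\Delta_R$ has $\dim\Ha^+$ eigenvalues of size $O(\ep^2)$; let $\mathcal L$ be the sum of their eigenspaces. These eigenvalues exhaust \eqref{count}, so all the others satisfy
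\begin{equation}\label{others}
\sum e^{-t_1\nu}\approx0 .
\end{equation}
In particular the other eigenvalues exceed $\ep^{5/4}$, and $v_\omega$ is within $O(\ep^{3/8})$ of $\mathcal L$.

Fix $\delta>0$, and choose the forms $\omega_0$ of Section \ref{s3} with $\|\omega_0-\omega\|<\delta$. Put
\[
v'_\omega=Z_\omega^{-1}\chi(H)\,e^{2\ep\phi_P(x)}\omega_0,
\]
where $\chi$ cuts off to $|H-\lambda/\ep|\le\ep^{-3/4}$. This form has compact support and $\|v'_\omega-v_\omega\|_\psi\le\delta+o(1)$. It has no $dH$ component, so it is coclosed for the weighted metric. For small $\delta$, the projections of the $v'_\omega$ to $\mathcal L$ are therefore coclosed forms that span $\mathcal L$. So $d^*$ vanishes on the subcomplex $\mathcal L$, and $\mathcal L=\ker\Delta_R$. Now \eqref{nosmall} follows from \eqref{others}.

Let $w$ be a closed form. Its restrictions to the slices $e(P)\times\{H\}$ are cohomologous. Hence
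\[
\langle w,v'_\omega\rangle_\psi=Z_\omega^{-1}\int\chi(H)e^{2\langle\lambda,H\rangle-\ep|H|^2}dH\ \langle\res[w],\omega\rangle=(1+o(1))Z_\omega\langle\res[w],\omega\rangle .
\]
So the map $w\mapsto(Z_\omega\langle\res[w],\omega\rangle)_\omega$ on $\ker\Delta_R$ is within $C\delta+o(1)$ of a unitary map. It does not depend on $\delta$. Thus $\res$ is an isomorphism, and $\log\vol(\hf_q)\approx\sum_{\deg\omega=q}\log Z_\omega$. This is \eqref{volumes}.
\end{proof}

\section{The analytic torsion and the Cheeger--M\"uller theorem for a locally symmetric space}\label{s8}

We first evaluate the two terms of \eqref{split}. Put $\ell=\log t_1+C_E$.

\begin{lem}\label{first}
$\M_{t_1}[\theta_{P,R}]-\ell\,\theta_P(\infty)\approx2\log T_P(E)$.
\end{lem}

\begin{proof}
For $t\le1$ apply Proposition \ref{small} with $v=\sqrt\sigma\,\ep H$, and integrate in $H$. Uniformly in $R$ and $\ep$, we get $\theta_{P,R}=O(t^{2/5})$ for $P\ne G$, and $\theta_{G,R}=\int_{f\le R}\vartheta^{\rm id}+O(t^{1/5})$. By this and \eqref{id}, we may pass to the limit under $\M_1$, first as $R\to\infty$ and then as $\ep\to0$.

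As $R\to\infty$, $\theta_{P,R}$ tends to $\Str_\reg[(\N+\frac{a_P}2)\gamma_P(\sqrt\sigma\lambda_P)e^{-t\Delta_P(\ep)}]$, boundedly on $[1,t_1]$. As $\ep\to0$ this tends to $\theta_P(t)$. On $[1,t_1]$ it equals $\theta_P(\infty)+O(t^{-2}+\ep^{1/2})$, by Proposition \ref{large} and (b). Since $\ep^{1/2}\log t_1\to0$, the lemma follows by dominated convergence.
\end{proof}

\begin{lem}\label{second}
There is a function $\Phi$, independent of $\ep$, such that
\[
\int_0^{t_1}\coth(\ep t)\sum_Pa_P\chi_{P,R}(t,\ep)\frac{dt}t\approx\frac{\Phi(\ep R)}\ep+u\Big(\ell-\log\frac\pi\ep\Big).
\]
\end{lem}

\begin{proof}
Let $P\ne G$. By Corollary \ref{sigma}, as $R\to\infty$ the function $\chi_{P,R}$ tends to
\[
\chi_P(\sigma)=\Str_\reg\big[\gamma_P(\sqrt\sigma\lambda_P)e^{-\sigma\Delta_P(0)}\big].
\]
We shall use $\coth(\ep t)=1/(\ep\sigma)$, and $dt/t=(1+O(\ep^2\sigma^2))\,d\sigma/\sigma$ for $t\le1/\ep$.

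\emph{The interval $[1,t_1]$.} By Proposition \ref{large} and (b), $\sum a_P\chi_P(\sigma)=u+O(\sigma^{-2})$. After the change of variable, the remainder contributes $c/\ep+O(\ep)$, with $c$ independent of $\ep$. The constant $u$ contributes $u(\M_{t_1}-\M_1)[\coth\ep t]$. We have $\M_1[\coth\ep t]=-1/\ep+O(\ep)$. Since $\coth\ep t=1+2\sum_{k\geq1}e^{-2\ep kt}$, we have
\[
\M[\coth\ep t]=2\frac d{dz}\Big|_{z=0}(2\ep)^{-z}\zeta(z)=-\log\frac\pi\ep .
\]
Hence $\M_{t_1}[\coth\ep t]=\ell-\log(\pi/\ep)+o(1)$.

\emph{The interval $(0,1]$, when $n_P\ge3$.} By Proposition \ref{small}, $\chi_{P,R}=O(t^{7/5})$ uniformly in $R$. So we may let $R\to\infty$ under the integral. The result is $\ep^{-1}\int_0^1\chi_P(\sigma)\sigma^{-2}d\sigma+O(\ep)$.

\emph{The interval $(0,1]$, when $n_P=2$.} Then $a_P=1$ by \eqref{dim}, and we identify $\af_P$ with $\R$. We first replace the condition $f\le R$ by $H\le R$. Both conditions force $H\le CR$.

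Consider the points $(x,H)$ with $f_P(x)\le R^{1/4}$. If $H\le CR^{1/4}$, both conditions hold. Otherwise $f^2=H^2+f_P(x)^2$ by Lemma \ref{weights}, and the two conditions differ only on an interval of length $O(R^{-1/2})$ in $H$. To the points with $f_P(x)>R^{1/4}$ we apply Proposition \ref{tail}. By Proposition \ref{small}, the replacement changes $\chi_{P,R}$ by at most
\[
C\ep\sqrt t\,\Big(R^{-1/2}t^{9/10}+R\min\big(t^{9/10},\,t^{-d-1}e^{-cR^{1/4}}\big)\Big).
\]
The integral of this against $dt/(\ep t^2)$ over $(0,1]$ tends to $0$ as $R\to\infty$.

By Corollary \ref{sigma}, the modified function equals
\[
\chi_P(\sigma,s)=\Str_\reg\Big[\big(\gamma_P(\sqrt\sigma\lambda_P)-\gamma_P(\sqrt\sigma(\lambda_P-s))\big)e^{-\sigma\Delta_P(0)}\Big],\qquad s=\ep R .
\]
By Proposition \ref{small} it is $O(\sigma^{9/10}\min(1,s\sqrt\sigma))$. So its contribution is $\ep^{-1}\int_0^1\chi_P(\sigma,s)\sigma^{-2}d\sigma+O(\ep)$, uniformly in $s$.

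We let $\Phi$ be the sum of all the coefficients of $1/\ep$ found above.
\end{proof}

\begin{theo}\label{main}
Let $G$ be a connected semisimple group over $\Q$ with no $\Q$-factor isogenous to $SL_2$. Let $\Gamma\subset G(\Q)\cap G(\R)^0$ be a neat arithmetic subgroup, and $X=\Gamma\bs S$. Let $E$ be the flat bundle associated to a generic representation, and $\hf$ an Eisenstein basis of $H^\bullet(X;E)$. Then
\[
\log\tau_{\rm R}(\overline X,E;\hf)=\log T_X(E)+\sum_{P\ne G}\log T_P(E),
\]
where $P$ runs over the $\Gamma$-classes of proper rational parabolic subgroups, and $T_P(E)$ is given in Definition \ref{defT}.
\end{theo}

\begin{proof}
By Proposition \ref{harm} and \eqref{infty},
\[
\Str(\N|\ker\Delta_R)=\Str(\N|\Ha^+)=\sum_P\theta_P(\infty)-\frac u2 .
\]
By \eqref{nosmall} and Proposition \ref{boundary},
\[
2\log T(X_R)\approx\M_{t_1}\Big[\int_{f\le R}\vartheta\Big]-\ell\Big(\sum_P\theta_P(\infty)-\frac u2\Big).
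\]
Insert \eqref{split}, and apply Lemmas \ref{first} and \ref{second}. The terms in $\ell$ cancel, and we obtain
\[
\log T(X_R)\approx\sum_P\log T_P(E)+\frac u4\log\frac\pi\ep-\frac{\Phi(\ep R)}{4\ep},
\]
where the sum includes $P=G$. On the other hand, by \eqref{cm} and \eqref{volumes},
\[
\log T(X_R)\approx\log\tau_{\rm R}(\overline X,E;\hf)+\frac u4\log\frac\pi\ep+\frac{c_1}\ep .
\]
Let $\delta$ be the left side minus the right side of the formula to be proved. Comparing the last two displays gives
\[
\limsup_{s\to\infty}\big|\tfrac14\Phi(s)+c_1+\ep\delta\big|=o(\ep)\qquad\text{as }\ep\to0 .
\]
Letting $\ep\to0$, we first get $\frac14\Phi(s)\to-c_1$ as $s\to\infty$. Then $\ep|\delta|=o(\ep)$, so $\delta=0$.
\end{proof}

\begin{rem}
We took the truncation parameter $\mathsf T$ sufficiently regular. The regularised traces are polynomials in $\mathsf T$ of bounded degree \cite[\S2]{Ar3}, and $\log\tau_{\rm R}(\overline X,E;\hf)$ is affine in $\mathsf T$. So the theorem extends to all $\mathsf T$. At Arthur's distinguished value of $\mathsf T$, the trace \eqref{trreg} with $Q=G$ and $\ep=0$ is the geometric side of the trace formula. Then $T_X(E)$ is the analytic torsion defined in \cite{MM1,MM2} for strongly acyclic $V$.
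\end{rem}

\begin{rem}\label{rankone}
Let $a_P=1$, and let $X_P$ be compact. Then $\gamma_P=\frac12(1+\erf)$, and $\theta_P$ is a sum over the joint eigenvalues $(\nu,\alpha)$ of $(\Delta_P,\lambda_P)$. Let $\nu>0$ and $\mu=\sqrt{\nu+\alpha^2}$. Differentiating in $\alpha$, one checks that
\[
\M\big[\gamma_P(\sqrt t\,\alpha)e^{-t\nu}\big]=-\frac12\log\nu+\frac12\log\frac{\mu+\alpha}{\mu-\alpha}.
\]
So the anomaly of such a face has the same form as the conical anomaly \eqref{hs} of \cite{HS}. In higher codimension the error function is replaced by the Gaussian measure of the chamber.
\end{rem}

If $V$ contains a $\Gamma$-invariant lattice $L$, the theorem is an exact formula for the torsion in the cohomology of $\Gamma$. Indeed, by \cite[\S2]{BV},
\[
\prod_q\Big(\frac{\operatorname{Reg}_q}{|H^q(\Gamma;L)_{\rm tors}|}\Big)^{(-1)^q}=T_X(E)\prod_{P\ne G}T_P(E),
\]
where $\operatorname{Reg}_q$ is the covolume of $\res(H^q(\Gamma;L))$ for the $L^2$ metric of $\Ha^+$. We conclude with the first case of higher rank, where the anomaly is topological.

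\begin{corol}\label{sl3}
Let $V\not\cong V^*$ be an irreducible representation of $SL_3$ with regular highest weight. There are constants $\kappa_0,\kappa_1,\kappa_2$, depending only on $V$ and the metric of $S$, such that for every neat subgroup $\Gamma$ of finite index in $SL_3(\Z)$,
\[
\log\tau_{\rm R}(\overline X,E;\hf)=\log T_X(E)+\kappa_0\,n+\kappa_1\chi_1+\kappa_2\chi_2 .
\]
Here $n$ is the number of $\Gamma$-classes of Borel subgroups. The numbers $\chi_1,\chi_2$ are the total Euler characteristics of the modular curves $X_P$ of the two types.
\end{corol}

\begin{proof}
By Lemma \ref{hyper} the theorem applies. If $P$ is a Borel subgroup, $X_P$ is a point and $T_P(E)$ depends only on $V$.

Let $P$ be maximal. Split $\Lambda\mathfrak u_P^*\otimes V$ into irreducible summands $\xi$ on which $\Box_P$ is scalar, and let $\Delta_\xi$ be the Laplacian of $X_P$ with coefficients in $\xi$. Since $\xi$ is self-dual for $SL_2$, the Hodge star identifies the regularised traces in degrees $0$ and $2$. So $\Str_\reg(\N e^{-t\Delta_\xi})=\Str_\reg e^{-t\Delta_\xi}$.

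Proposition \ref{tail}, Theorem \ref{gauss} and the first assertion of Proposition \ref{boundary} use neither \eqref{dim} nor genericity. So they apply to $(X_P,\xi)$. With $y=-1$ and $\ep\to0$, they give
\[
\Str_\reg e^{-t\Delta_\xi}=\chi(X_P)\dim\xi+n(P)\erf(l_\xi\sqrt t).
\]
Here $n(P)$ is the number of cusps of $X_P$, and $\pm l_\xi$ are the two weights of the Lie algebra cohomology at a cusp. The other contributions of a cusp cancel in pairs.

By \eqref{kostant}, $\log T_P(E)$ is therefore a linear combination of $\chi(X_P)$ and $n(P)$, with coefficients that depend only on $V$ and the type of $P$. For each type the numbers $n(P)$ add up to $n$.
\end{proof}

\appendix
\section{A uniform estimate for supertraces}\label{app}

Let $Z$ be a complete Riemannian manifold of dimension $m$, and $E$ a flat bundle on it with a metric. We assume that both have bounded geometry. Let $\psi$ be a smooth function such that the potential of the deformed Laplacian in \eqref{weitz} is bounded below, and let $\tilde K_t$ be the heat kernel.

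In an orthonormal frame, every degree preserving endomorphism of $\Lambda T^*Z\otimes E$ can be written uniquely as $a=\sum_{|I|=|J|}e^I\iota_J\otimes a_{IJ}$, with $a_{IJ}\in\operatorname{End}E$. Let $\mathcal F_k$ be the span of the terms with $|I|\le k$. Then $\mathcal F_j\mathcal F_k\subset\mathcal F_{j+k}$, and the supertrace vanishes on $\mathcal F_{m-1}$. For $t\le1$ put $|a|_t^2=\sum t^{-|I|}|a_{IJ}|^2$. Let $\|A\|_t$ be the norm of left multiplication by $A$ with respect to $|\cdot|_t$. Then
\begin{equation}\label{filtr}
|\str a|\le Ct^{m/2}|a|_t,\qquad\|A\|_t\le Ct^{-k/2}|A|\quad\text{for }A\in\mathcal F_k .
\end{equation}

\begin{lem}\label{getzler}
Let $x\in Z$ and $s\ge0$. Suppose that $|\nabla\psi|\ge cs-C$ and $|\nabla\psi|+|\nabla^2\psi|\le C(1+s)$ on the unit ball around $x$. Let $g$ be an automorphism of $(Z,E,\psi)$ that preserves the metrics and moves $x$ by a small distance $\ell$. Suppose that its differential at $x$ differs from parallel transport by at most $C\ell$. Then for $t\le1$ and every degree preserving $A$,
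\[
\big|\str\big(Ag\tilde K_t(g^{-1}x,x)\big)\big|\le C\|A\|_t\big(e^{-cts^2-c\ell^2/t}+e^{-c/t}\big).
\]
\end{lem}

\begin{proof}
Choose a coordinate ball of fixed radius around $x$, with coordinates $y$, and orthonormal frames on it with bounded derivatives. By domination, replacing $\tilde K_t$ by the Dirichlet kernel of the ball costs $O(e^{-c/t})$.

Write $d=\sum e^i(\nabla_i+\omega_i)$, with $\nabla$ unitary and $\omega_i$ self-adjoint. The Laplacian is
\[
-\sum_i(\nabla_i-\omega_i)(\nabla_i+\omega_i)-\sum_{i,j}e^i\iota_j\,[\nabla_i+\omega_i,\nabla_j-\omega_j],
\]
and the deformation adds $\partial_i\psi$ to $\omega_i$. The connection forms and the curvature lie in $\mathcal F_1$. So the deformed operator has the form
\[
\Delta_0+\sum_ib_i\partial_i+c_2+c_1+|\nabla\psi|^2 .
\]
Here $\Delta_0\ge0$ is the scalar Laplacian, $b_i\in\mathcal F_1$ and $c_2\in\mathcal F_2$ are bounded, and $c_1\in\mathcal F_1$ has norm $O(1+s)$.

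We let this operator act by left multiplication on endomorphism valued functions $w$, with the norm $|\cdot|_t$ for the fixed $t$. We also conjugate it by $e^{\langle p,y\rangle}$, for a covector $p$. By \eqref{filtr}, the first order coefficients then have norm $O(t^{-1/2}+|p|)$. The terms of order zero other than $|\nabla\psi|^2$ have norm $O(t^{-1}+st^{-1/2}+|p|^2)$.

Let $w$ solve the heat equation in the time variable $t'$. The Cauchy--Schwarz inequality absorbs the first order terms in $-2|\nabla w|_t^2$, and gives
\[
(\partial_{t'}+\Delta_0)|w|_t^2\le\Xi\,|w|_t^2,\qquad \Xi=C(t^{-1}+st^{-1/2}+|p|^2)-2\inf|\nabla\psi|^2 .
\]
By the maximum principle, the semigroup at time $t/2$ maps $L^2$ to $L^\infty$ with norm at most $Ct^{-m/4}e^{\Xi t/4}$. The adjoint system satisfies the same bounds. So the kernel at time $t$ is bounded by $Ct^{-m/2}e^{\Xi t/2}$.

Undo the conjugation, and choose $p$ of length $c\ell/t$ in the direction joining $x$ and $g^{-1}x$. Since $Cs\sqrt t-t\inf|\nabla\psi|^2\le C-cts^2$, the Dirichlet kernel satisfies
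\[
|\tilde K_t(g^{-1}x,x)|_t\le Ct^{-m/2}e^{-cts^2-c\ell^2/t}.
\]
In our frames $g$ acts as the exponential of an element of $\mathcal F_1$ of size $O(\ell)$, times a unitary map of $E$. So $\|g\|_t\le Ce^{C\ell/\sqrt t}$, which is absorbed by the Gaussian factor. The lemma follows from \eqref{filtr}.
\end{proof}

\end{document}
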